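\documentclass[12pt, leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{Black holes from arbitrarily small smooth perturbations in the Einstein-Vlasov system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider smooth, spherically symmetric, asymptotically flat data of any size for the Einstein-Vlasov system. We show that every non-vacuum datum is the endpoint of a continuous curve of data which form black holes and have complete future null infinity. The metric and second fundamental form are constant along the curve, while the distribution function and the energy-momentum tensor converge uniformly with all their derivatives. This proves weak cosmic censorship for the model, with genericity understood as positive codimension in the $C^\infty$ topology. It also shows that Minkowski space is unstable in that topology. Each perturbation has compact support, but the momentum supports are not uniformly bounded.
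\end{abstract}

\section{Introduction}
\subsection{The main results}
In general relativity, a self-gravitating gas of collisionless particles obeys the Einstein-Vlasov system:
\begin{equation}\label{EV}
\left\{\begin{aligned}
& G_{ab}[g]=8\pi T_{ab}\\
& T_{ab}=\int_{\R^3} p_ap_b\,f\,\frac{dp}{p^0}\\
& Xf=0.
\end{aligned}\right.
\end{equation}
The unknowns are a Lorentzian metric $g$, with Einstein tensor $G[g]$, and a function $f\ge0$ on the future unit mass shell. The vector field $X$ generates the geodesic flow, the integral is written in an orthonormal frame, and $p^0=\sqrt{1+|p|^2}$. The speed of light, the gravitational constant and the rest mass equal one. See \cite{A} for a survey.

Initial data consist of a Riemannian metric $\bar g$ on $\Sigma=\R^3$, a second fundamental form $k$, and a function $f_0\geq 0$ on $T\Sigma$, subject to the constraint equations. We call them \emph{admissible} if they are smooth, spherically symmetric and asymptotically flat, $f_0$ has compact support, and the area of the spheres of symmetry strictly decreases in the future ingoing null direction. This is the class used in \cite{DR}. Each such datum has a unique maximal development \cite{CB}. Distribution functions will be compared in the norms
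$$\|f\|_{d,\sigma}=\sum_{|\alpha|\le d}\ \sup_{x,p}\ (p^0)^\sigma\,|\partial_{x,p}^\alpha f(x,p)|,$$
where $(x,p)$ are Cartesian coordinates on $T\Sigma$.

The weak cosmic censorship conjecture asserts that generic data have a development with complete future null infinity. Our first result produces such data next to any given datum, and it does so without changing the initial geometry.

\begin{theorem}\label{T1}
Let $(\bar g,k,f_0)$ be admissible, and let $U\subset\Sigma$ be an open ball about the center over which $f_0$ does not vanish identically. There is a family $f_\eta$, $0<\eta\le1$, continuous in $\eta$ in every norm $\|\cdot\|_{d,\sigma}$, with the following properties.
\begin{enumerate}
\item The data $(\bar g,k,f_\eta)$ are admissible, and $f_\eta=f_0$ outside $U$.
\item As $\eta\to0$,
$$\|f_\eta-f_0\|_{d,\sigma}\to0\qquad\text{for every } d\ge0 \text{ and every }\sigma<4,$$
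and the initial energy-momentum tensor of $f_\eta$ converges to that of $f_0$ in every $C^d$ norm.
\item For every $\eta\in(0,1]$, the future domain of dependence of $U$ in the development of $(\bar g,k,f_\eta)$ contains a trapped sphere. In particular, this development contains a black hole and has complete future null infinity.
\end{enumerate}
\end{theorem}

Admissible vacuum data are flat. Hence any datum leading to a naked singularity is the endpoint of a curve whose other points all satisfy the conclusion of weak cosmic censorship. This is positive codimension of the kind established by Christodoulou \cite{Ch} for the scalar field, with a curve in place of a line. Nothing is assumed about the singularities of the original solution.

The same construction applies next to the vacuum.

\begin{theorem}\label{T2}
There are metrics $\bar g_i$, converging to the Euclidean metric in every $C^d$ norm and with ADM masses tending to zero, and functions $f_i,f_i'$ supported over the unit ball, such that:
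\begin{enumerate}
\item The data $(\bar g_i,0,f_i)$ and $(\bar g_i,0,f_i')$ are admissible and contain no trapped sphere.
\item Both $f_i$ and $f_i'$ tend to zero in $\|\cdot\|_{d,\sigma}$ for every $d$ and every $\sigma<4$, and their energy-momentum tensors tend to zero in every $C^d$ norm.
\item The development of $(\bar g_i,0,f_i)$ is geodesically complete, while that of $(\bar g_i,0,f_i')$ contains a black hole.
\end{enumerate}
\end{theorem}

The choice of topology matters. The momentum support of $f_\eta$ grows without bound as $\eta\to0$. For small $f_0$ this cannot be avoided, because of the small data theorem \cite{RR}. The set of data forming a trapped sphere is open under smooth perturbations with supports in a fixed compact set, but we do not claim that it is open in the norms above. We also do not decide whether cosmic censorship is generic when $\sigma\ge4$, or when the momentum supports must remain uniformly bounded.

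\subsection{Background and previous results}
Rein and Rendall \cite{RR} proved that small spherically symmetric data disperse. For large data, a first singularity outside the trapped region must occur at the center. This was shown in Schwarzschild coordinates in \cite{RRS} and for the maximal development by Dafermos and Rendall \cite{DR}. Together with work of Dafermos \cite{D}, it reduces weak cosmic censorship to showing that generic data either form a trapped surface or are future geodesically complete \cite[Corollary 2]{DR}. Trapped surfaces and black holes have been obtained for special classes of data, for instance in \cite{Re,AKR,AR}. To our knowledge, they were not known to form arbitrarily near a general datum. Theorem~\ref{T1} verifies the criterion of \cite{DR} in the topology described above.

For the spherically symmetric scalar field, Christodoulou \cite{Ch} proved that naked singularities are unstable in a class of low regularity. His examples are stable under sufficiently regular perturbations \cite{Z}, so there too the answer depends on the topology. His proof uses the infinite blueshift along the past cone of a given singularity. Here the perturbation creates its own blueshift.

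Several ingredients have earlier sources. That an ingoing shell gains energy when it crosses an outgoing one goes back to Dray and 't~Hooft \cite{DtH}. Moschidis showed that this interaction causes breakdown at the axis for null dust \cite{M1}, and used energy transfer between narrow Vlasov beams to prove the instability of anti-de Sitter space \cite{M2}. Thin, nearly radial shells that turn a small density into a large one appear for the Vlasov-Poisson system in \cite{BCP}. Advanced coordinates were used to detect trapped surfaces for \eqref{EV} in \cite{AR}. What we add is a sequence of weak beams of rapidly decreasing widths whose blueshifts accumulate on an arbitrary background, and a way to hide these beams in a prescribed initial geometry.

\subsection{Advanced coordinates}
On $\Sigma$, let $s$ be the distance to the center, $R(s)$ the area radius, $e_1=\partial_s$, and $\mathbf n$ the future unit normal. Let $\Q$ be the quotient of the future development by rotations, and $r$ its area radius. We choose null coordinates $(u,v)$ with $v=s=-u$ on $\Sigma$ and $u=v$ at the center, so that $v$ is constant along ingoing rays. Then $\Q$ is a relatively open past subset of $\{|u|\le v\}$, and $\Q\cap\{v<s'\}$ is the future domain of dependence of $\{s<s'\}$. An ingoing ray is \emph{regular} if it reaches the center within $\Q$. The labels $v$ of the regular rays form an interval $[0,V_*)$.

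The inequality $\partial_ur<0$ propagates from $\Sigma$ to $\Q$ \cite{DR}. We may therefore use $(v,r)$, with $r\le R(v)$, as coordinates:
$$g=-e^{2\beta}(1-\mu)\,dv^2+2e^\beta\,dv\,dr+r^2d\omega^2,\qquad \mu=\frac{2m}{r}.$$
A sphere is trapped exactly when $\mu>1$. On $\Sigma$,
\begin{equation}\label{bdry}
\beta(v,R(v))=-\log\nu(v),\qquad \nu=(e_1-\mathbf n)r>0,
\end{equation}
and $\nu$ depends only on $(\bar g,k)$. The factor $e^{-\beta(v,0)}$ measures the blueshift along the ray $v$ from $\Sigma$ to the center.

A particle is described by $r$, the covariant momentum $q=p_r>0$, and its squared angular momentum $\ell$, which is conserved. We discard the null set $\ell=0$. Put
$$W=1+\frac{\ell}{r^2},\qquad w=\frac{e^\beta W}{q},\qquad y=e^\beta q,\qquad h=w+y.$$
The mass shell relation gives $H:=-p_v=\frac12\big((1-\mu)y+w\big)$. With $v$ as time, the characteristics satisfy
\begin{equation}\label{char}
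\dot r=\partial_qH=\frac{e^\beta(1-\mu)}{2}-\frac{w}{2q},\qquad
\dot q=-\partial_rH=-\beta_rH+\frac{\mu_ry}{2}+\frac{\lambda w}{r},
\end{equation}
where $\lambda=\ell/(r^2W)\in[0,1]$. The conserved particle measure is $4\pi^2f\,dr\,dq\,d\ell$. Writing
$$\av{\phi}=4\pi^2\iint\phi\,f\,dq\,d\ell,\qquad \E=\av{h},$$
we have the Einstein equations
\begin{equation}\label{ein}
r\beta_r=\av q,\qquad m_r=e^{-\beta}\av H,\qquad m_v=-e^{-\beta}\av{H\dot r}.
\end{equation}
A subscript, as in $\av q_b$ or $\E_b$, means that $f$ is replaced by $b$. Finally, if $p_1$ and $p_\perp$ are the radial and tangential parts of $p\in T\Sigma$, then on $\Sigma$
\begin{equation}\label{onSigma}
w=p^0-p_1,\qquad q=\frac{p^0+p_1}{\nu},\qquad \ell=R^2|p_\perp|^2.
\end{equation}

We use four known results.
\begin{enumerate}
\item[(F1)] \cite[Theorem 1]{DR}. Suppose that a rectangle $[u_1,u_2]\times[v_1,v_2]\subset\{|u|<v\}$ lies in $\Q$, except possibly for its future corner, and contains no trapped sphere. Then the corner lies in $\Q$.
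\item[(F2)] \cite{D}, \cite[Section 12]{DR}. A development of admissible data that contains a trapped sphere contains a black hole and has complete future null infinity.
\item[(F3)] \cite{RR}. Data with $\mathbf nr=0$, that is, data in Schwarzschild coordinates, are determined by $f_0$. Given bounds for the support of $f_0$ in position and momentum, if $\|f_0\|_\infty$ is small enough then the solution is global and geodesically complete. It is smooth when $f_0$ is.
\item[(F4)] Cauchy stability; see \cite{Ri}. On compact subsets of the development, the solution depends continuously in $C^\infty$ on smooth data whose distribution functions are supported in a fixed compact set.
\end{enumerate}

\subsection{Paper organization}
Section~\ref{proofs} constructs the data and proves Theorems~\ref{T1} and \ref{T2}. The estimates for a single beam, and the continuation criterion on which they rely, are proved in Section~\ref{lemmas}.

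\section{Proof of the main results}\label{proofs}

\subsection{Class of initial data}\label{class}
Fix $(\bar g,k,f_0)$ and $U$ as in Theorem~\ref{T1}. If the future domain of dependence of $U$ already contains a trapped sphere, we take $f_\eta=f_0$. Assume from now on that it does not.

We first find $s_0>0$, smaller than the radius of $U$, such that $f_0$ does not vanish identically over $s=s_0$ and the ray $v=s_0$ is regular. Let $s_*$ be the infimum of $s$ on the support of $f_0$. If $s_*=0$, local existence suffices. If $s_*>0$, then $f=0$ and $\beta=-\log\nu(v)$ on $\Q\cap\{v\le s_*\}$. Lemma~\ref{L2} then gives $V_*>s_*$, and we take $s_0$ slightly larger than $s_*$.

Fix an interval $I=[s_0,s_1]$ with $s_1>s_0$ smaller than the radius of $U$. Throughout, $c$ and $C$, with or without numerical subscripts, are positive constants depending only on $(\bar g,k,f_0)$ and $I$.

\medskip\noindent\textbf{Beams.}
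Fix a nonzero $\zeta\in C_c^\infty((1,2);[0,1])$. For $0\le a\le1$, $0<\delta\le1$, $P\ge1/\delta$ and $[s',s'+2\delta]\subset I$, the \emph{beam} of amplitude $a$ and width $\delta$ at $s'$ is
\begin{equation}\label{beam}
b=\frac{a}{\delta^2P^4}\ \zeta\Big(1+\frac{s-s'}{\delta}\Big)\,\zeta\Big(-\frac{p_1}{P}\Big)\,\zeta\Big(\frac{|p_\perp|}{\delta P}\Big).
\end{equation}
It is supported in $s'<s<s'+\delta$, and its energy density is at most $Ca$. By \eqref{onSigma}, its support and its total particle number $N$ satisfy
\begin{equation}\label{beamprop}
2P\le w\le5P,\quad h\le CP,\quad c\,\delta^2P^2\le\ell\le C\delta^2P^2,\quad N\ge \frac{c\,a\delta}{P}.
\end{equation}
When $a=0$ the beam is absent, and no condition on $P$ is needed.

\medskip\noindent\textbf{Size.}
We need a bound on the rest of the matter that is insensitive to $P$. A function $\psi\ge0$ has \emph{size at most $\Lambda$} on a set $S\subset\Q$ if, over $S$,
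$$\psi\le\sum_i\Lambda_i\,h_i^{-4}\,\mathbf 1_{\{h\le h_i\}}$$
for finitely many positive numbers $h_i,\Lambda_i$ with $\sum_i\Lambda_i\le\Lambda$. Size is subadditive in $\psi$ and in $S$. If $\psi$ is transported along characteristics on which $h$ at most doubles, its size is multiplied by at most $16$.

\medskip\noindent\textbf{Steps.}
Consider admissible data with the geometry $(\bar g,k)$. We say that their development makes a \emph{step} with parameters $(s',\delta,a,\Lambda,B)$, where $\Lambda\ge1$ and $B\ge0$, if:
\begin{enumerate}
\item The ray $v=s'$ is regular and $\beta(s',0)\ge-B$.
\item There is no trapped sphere in $\Q\cap\{v\le s'+2\delta\}$.
\item In the strip $s'\le v\le s'+2\delta$ we have $f=\psi+b$. Here $b$ solves the Vlasov equation with data \eqref{beam}, and $\psi\ge0$ has size at most $\Lambda$ on the \emph{entrance} of the strip, that is, on the ray $v=s'$ together with $\Sigma\cap\{s'\le s\le s'+2\delta\}$.
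\end{enumerate}
Lemmas~\ref{L3} and \ref{L4} provide constants $C_0,C_1$ and continuous functions $K(\Lambda,B)\ge1$ and $\kappa(B)\in(0,1]$, all independent of $P$, with the following properties. Every step with $K\delta\le1$ satisfies
\begin{equation}\label{ceiling}
a\le C_0\,e^{\beta(s',0)}.
\end{equation}
If moreover $a\le\kappa$, then the ray $v=s'+2\delta$ is regular, $f$ has size at most $16\Lambda+C_1a\delta^{-2}$ on it, and
\begin{equation}\label{gain}
\kappa a-K\delta\ \le\ \beta(s',0)-\beta(s'+2\delta,0)\ \le\ \frac a\kappa+K\delta.
\end{equation}

\medskip\noindent\textbf{Keeping the geometry fixed.}
Let $\xi=p_1/p^0$, and for an initial distribution $f$ put
$$M[f](s)=\Big(\int p^0\xi^i f\,dp\Big)_{i=0,1,2}.$$
These are the energy density, the radial current and the radial pressure. The constraints involve $f$ only through the first two.

Since $\xi$ has no critical point, the image of the measure $p^0f_0(s_0,p)\,dp$ under $\xi$ has a nonzero density $\varpi\in C_c^\infty((-1,1))$. Set $\varphi(z)=c\,\zeta(|z|)\,\varpi(z_1/|z|)$, with $c$ chosen so that the image of $|z|\varphi\,dz$ under $z_1/|z|$ is $\varpi\,d\xi$. Let $\varphi_P(p)=P^{-4}\varphi(p/P)$. As $P\to\infty$,
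$$G_P:=\Big(\int p^0\xi^{i+j}\varphi_P\,dp\Big)_{0\le i,j\le2}\ \longrightarrow\ G_\infty:=\Big(\int\xi^{i+j}\varpi\,d\xi\Big)_{0\le i,j\le2}.$$
The matrix $G_\infty$ is positive definite, and its first column is $M[f_0](s_0)$. Hence, if $P_0\ge1$ is large and $\delta_0$ is small,
\begin{equation}\label{near}
\big|G_P^{-1}M[f_0](s)-(1,0,0)\big|_{\ell^1}\le\tfrac14\qquad\text{for }P\ge P_0,\quad s_0\le s\le s_0+6\delta_0.
\end{equation}

Let $B_0=\max\{0,-\beta(s_0,0)\}$ in the original solution. Let $\Lambda_0\ge1$ bound the size of that solution on the ray $v=s_0$ plus the size of $f_0+2\varphi_P$ on $\Sigma\cap\{s\in I\}$. We can choose $\Lambda_0$ independently of $P$. Fix $\delta_0$ so that \eqref{near} holds, $s_0+6\delta_0\le s_1$, and $K(\Lambda_0,B_0)\delta_0\le1$. Fix a smooth $\chi(s)\in[0,1]$, supported in $[s_0,s_0+6\delta_0]$ and equal to one on $[s_0+2\delta_0,s_0+5\delta_0]$.

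Given $\eta\in(0,1]$ and finitely many beams $b_j$ with a common $P\ge P_0$, whose $s$-supports are disjoint and contained in $\{\chi=1\}$, define
\begin{equation}\label{data}
f=(1-\eta\chi)f_0+\big(\alpha_0+\alpha_1\xi+\alpha_2\xi^2\big)\varphi_P+\sum_jb_j,
\end{equation}
where
$$(\alpha_0,\alpha_1,\alpha_2)(s)=G_P^{-1}\Big(\eta\chi M[f_0]-\sum_jM[b_j]\Big).$$
Then $M[f]=M[f_0]$. By \eqref{near} there is $c_1\in(0,1]$ such that, if every amplitude is at most $c_1\eta$, the polynomial in \eqref{data} lies between $\frac12\eta\chi$ and $\frac32\eta\chi$. In that case $(\bar g,k,f)$ is admissible, and $f-\sum_jb_j$ is nonnegative and has size at most $\Lambda_0$ on $\Sigma\cap\{s\in I\}$. Note that adding a beam changes $f$ only on the $s$-support of that beam.

\subsection{Proof of Theorem~\ref{T1}}
By \eqref{gain}, a weak beam raises the central blueshift by a definite factor. The next beam is so thin that it passes before this gain is lost, and the gains accumulate. Once the blueshift is large compared with $1/\eta$, a final beam of amplitude $c_1\eta$ violates \eqref{ceiling}, and so a trapped sphere must be present. The parameter $P$ is chosen last and serves to make the perturbation small.

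\begin{proof}
\emph{Parameters.} For $\eta\in(0,1]$ set
$$\hat a=c_1\eta,\qquad B=\max\Big\{B_0+3,\ 5+\log\frac{C_0}{\hat a}\Big\},\qquad \kappa=\kappa(B),\qquad a=\min\{\kappa,\hat a\}.$$
Let $C_2$ be an upper bound for $|\log\nu|$ on $I$. By \eqref{bdry} and $\beta_r\ge0$, we have $\beta\le C_2$ for $v\in I$. Put
$$L=1+\frac{B+C_2}{\kappa a},\qquad J=\lceil L\rceil+1.$$
Starting from $v_0=s_0$, $\delta_0$ and $\Lambda_0$, define for $j\ge1$
$$v_j=v_{j-1}+2\delta_{j-1},\qquad \Lambda_j=16\Lambda_{j-1}+C_1\delta_{j-1}^{-2}+\Lambda_0,$$
$$\delta_j=\min\Big\{\frac{\delta_{j-1}}2,\ \frac{2^{-j-1}}{K(\Lambda_j,B)}\Big\}.$$
Let $\hat v=\lim v_j\le s_0+4\delta_0$. All these quantities except $J$ are continuous in $\eta$, and $J$ is locally bounded. We can therefore choose a continuous function $\hat\delta(\eta)$ with $0<\hat\delta\le\min\{\eta,\delta_{J+1}\}$. Set
$$P=P_0\,e^{1/\hat\delta}.$$
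The function $f_\eta$ will be given by \eqref{data}, with a beam of width $\delta_j$ and amplitude $a_j\in[0,a]$ at $v_j$ for each $j\geq1$, and a final beam of width $\hat\delta$ and amplitude $\hat a$ at $\hat v$. We will have $a_j=0$ for $j\ge L+1$, and in particular for $j\ge J$.

\smallskip
\emph{Amplitudes.} Let $\Theta(x)=\min\{1,\max\{x,0\}\}$. We construct continuous functions $a_j(\eta)$ by induction. Suppose that $a_1,\dots,a_{j-1}$ are given. They determine the data on $\{s\le v_j\}$, and hence the development on $\{v\le v_j\}$. Let $Z_j$ be the set of $\eta$ for which this region contains no trapped sphere. It is closed in $(0,1]$ by (F4), and $Z_j\subset Z_{j-1}$ for $j\geq2$. We prove along the way that, for $\eta\in Z_j$, the ray $v_j$ is regular, $f$ has size at most $\Lambda_j-\Lambda_0$ on it, and
\begin{equation}\label{ind}
\beta_j:=\beta(v_j,0)\ge-B+1-\sum_{1\le i<j}2^{-i}.
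\end{equation}

For $j=1$, the development makes the step $(s_0,\delta_0,0,\Lambda_0,B_0)$. This gives the first two claims, and \eqref{gain} gives $\beta_1\ge-B_0-1\ge-B+1$.

Suppose that the claims hold for $j$. By (F4), $\beta_j$ is continuous on $Z_j$. Extend $\Theta(\beta_j+B-2)$ from $Z_j$ to a continuous function $\Theta_j:(0,1]\to[0,1]$, and set
$$a_j=a\,\Theta(L+1-j)\,\Theta_j.$$
For $\eta\in Z_{j+1}$, the development makes the step $(v_j,\delta_j,a_j,\Lambda_j,B)$, and $a_j\le\kappa$. Thus the ray $v_{j+1}$ is regular, the size bound holds on it, and
\begin{equation}\label{rec}
\kappa a_j-2^{-j}\le\beta_j-\beta_{j+1}\le \frac{a_j}{\kappa}+2^{-j}.
\end{equation}
If $\beta_j\le-B+2$, then $a_j=0$ and $\beta_{j+1}\ge\beta_j-2^{-j}$. Otherwise $\beta_{j+1}\ge-B+1-2^{-j}$. In both cases \eqref{ind} holds for $j+1$. This completes the induction.

The resulting data $(\bar g,k,f_\eta)$ are admissible and agree with the original data outside $U$. Locally in $\eta$ only finitely many beams occur, so $f_\eta$ is continuous in $\eta$ with locally bounded supports.

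\smallskip
\emph{The trapped sphere.} Fix $\eta$, and suppose that there is no trapped sphere in $\{v\le\hat v+2\hat\delta\}$. Then $\eta\in Z_j$ for all $j$.

We claim that $\beta_j\le-B+3$ for some $j\le J$. If not, then $a_j=a$ for $1\le j\le\lfloor L\rfloor$, and \eqref{rec} gives
$$\beta_{\lfloor L\rfloor+1}\le C_2+1-\lfloor L\rfloor\kappa a\le-B+1,$$
a contradiction.

The passage from $v_J$ to $\hat v$ is a single step with amplitude zero, size $\Lambda_J$, and width $\sum_{j\ge J}\delta_j\le2\delta_J$. By \eqref{gain} it changes $\beta(\cdot,0)$ by at most $2^{-J}$. Hence the ray $\hat v$ is regular and $f$ has size at most $16\Lambda_J$ on it. Using \eqref{ind}, \eqref{rec} and the claim, we find
$$-B\le\beta(\hat v,0)\le-B+4.$$
The development therefore makes the step $(\hat v,\hat\delta,\hat a,\Lambda_{J+1},B)$, and $K(\Lambda_{J+1},B)\hat\delta\le1$. Now \eqref{ceiling} and the definition of $B$ give
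$$\hat a\le C_0e^{4-B}\le\hat a/e,$$
which is absurd. So a trapped sphere exists. It lies in the future domain of dependence of $U$, since $\hat v+2\hat\delta\le s_1$. The rest of the third assertion is (F2).

\smallskip
\emph{Convergence.} By \eqref{beam} and \eqref{data},
$$f_\eta-f_0=-\eta\chi f_0+P^{-4}F_\eta(x,p/P),$$
where $F_\eta(x,z)$ is supported in $s\in I$, $1\le|z|\le3$. The beams present have disjoint supports, amplitudes at most one, and widths at least $\hat\delta$. Hence $\|F_\eta\|_{C^d}\le C(d)\hat\delta^{-d-2}$, and
$$\|f_\eta-f_0\|_{d,\sigma}\le C(d,\sigma)\big(\eta+\hat\delta^{-d-2}P^{\sigma-4}\big).$$
This tends to zero for $\sigma<4$, because $P\ge e^{1/\hat\delta}$ and $\hat\delta\le\eta$.

The energy density, current and radial pressure do not depend on $\eta$. The only other component of $T_{ab}$ is the tangential pressure, which is determined by these and the trace $-\int f\,dp/p^0$. The $C^d$ norm of $\int(f_\eta-f_0)\,dp/p^0$ is at most $C(d)(\eta+\hat\delta^{-d-2}P^{-2})$, which also tends to zero.
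\end{proof}

\subsection{Proof of Theorem~\ref{T2}}
We apply Theorem~\ref{T1} to a sequence of dispersing solutions.

\begin{proof}
Fix a nonzero smooth function $\phi\ge0$ of $(r,|p|)$, with compact support contained in $\{0<r<1\}$. Let $\epsilon_i\to0$ be small positive numbers, and set $f_i=\epsilon_i\phi$ and
$$\bar g_i=\Big(1-\frac{2m_i(r)}r\Big)^{-1}dr^2+r^2d\omega^2,\qquad m_i(r)=4\pi\int_0^r\tau^2\!\int p^0f_i(\tau,|p|)\,dp\,d\tau.$$
The data $(\bar g_i,0,f_i)$ are admissible and contain no trapped sphere. They converge to the trivial data in the stated sense, and their developments are geodesically complete by (F3).

Apply Theorem~\ref{T1} with $U=\{r<1\}$. Let $f_i'$ be a member of the resulting family with $\eta$ so small that $\|f_i'-f_i\|_{i,4-1/i}\le1/i$ and the energy-momentum tensors differ by at most $1/i$ in $C^i$.
\end{proof}

\section{Lemmas}\label{lemmas}
The first lemma controls the metric and the characteristics through the single quantity $\E$. Its main feature is that \eqref{betav} is linear in $\E$ and requires no lower bound on $\beta$.

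\begin{lemma}\label{L1}
Consider admissible data with geometry $(\bar g,k)$, and suppose that $\Q\cap\{v\le V\}$ contains no trapped sphere. In this region,
\begin{equation}\label{basic}
0\le\mu\le1,\qquad 0\le e^\beta r\beta_r\le\E,\qquad 0\le e^\beta m_r\le\tfrac12\E,\qquad |q\dot r|\le\tfrac12h.
\end{equation}
Wherever $\psi$ has size at most $\Lambda$,
\begin{equation}\label{size}
\E_\psi\le4\pi^2\Lambda\,e^{-3\beta}r^2.
\end{equation}
For $v\in I$ with $v\le V$, we have $\beta\le C$ and
\begin{equation}\label{betav}
|\beta_v(v,r)|\le C+\frac{\E(v,r)}{2r}+\frac32\int_r^{R(v)}\frac{\E(v,\tau)}{\tau^2}\,d\tau,
\end{equation}
and along characteristics
\begin{equation}\label{hw}
\Big|\frac{\dot h}{h}\Big|\le|\beta_v|+\frac{2(\E+e^\beta\mu)}{r},\qquad
\Big|\frac{\dot w}{w}\Big|\le|\beta_v|+\frac{2(\E+e^\beta)}{r}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\mu\le1$, we have $H\ge w/2>0$, and so $m_r\ge0$. Along an outgoing ray $dr/dv=e^\beta(1-\mu)/2$, and \eqref{char}, \eqref{ein} give
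\begin{equation}\label{massflux}
\frac{dm}{dv}=e^{-\beta}\Big\langle H\,\frac{w}{2q}\Big\rangle\ge0.
\end{equation}
Thus $m$ is nondecreasing outward along $\Sigma$ and along outgoing rays. It vanishes at the center, so $m\ge0$. The rest of \eqref{basic} follows from \eqref{ein}, $H\le h/2$, and $2q\dot r=(1-\mu)y-w$. The bound $\beta\le C$ follows from \eqref{bdry} and $\beta_r\geq0$.

On $\{h\le h_i\}$ we have
\begin{equation}\label{ranges}
q\le e^{-\beta}h_i,\qquad \ell\le r^2W=r^2e^{-2\beta}wy\le r^2e^{-2\beta}h_i^2.
\end{equation}
Integration over this set gives \eqref{size}.

The flow \eqref{char} preserves $dr\,dq$. Hence any solution of the Vlasov equation satisfies $\partial_v\av q+\partial_r\av{q\dot r}=\av{\dot q}$, that is,
\begin{equation}\label{moment}
\partial_v\frac{\av q}{r}+\partial_r\frac{\av{q\dot r}}{r}=\frac{\av{\dot q}}{r}-\frac{\av{q\dot r}}{r^2}.
\end{equation}
For the full distribution $f$, we insert $\av H=e^\beta m_r$, $\av y=e^\beta r\beta_r$ and $r\mu_r=2m_r-\mu$ into \eqref{char}. The terms quadratic in $f$ cancel, leaving
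$$\av{\dot q}=-\frac{\mu\av y}{2r}+\frac{\av{\lambda w}}r,\qquad\text{so that}\qquad |\av{\dot q}|\le\frac{\E}r.$$
The first term in \eqref{moment} is $\partial_r\beta_v$. On $\Sigma\cap\{s\in I\}$, \eqref{onSigma} bounds $\E$ by a multiple of the energy density, which is fixed by $(\bar g,k)$. Hence $\E\le C$ there, and differentiating \eqref{bdry} gives $|\beta_v|\le C$ there. Integrating \eqref{moment} from $r$ to $R(v)$ proves \eqref{betav}.

Finally, \eqref{char} gives $\dot r+H/q=e^\beta(1-\mu)$ and $\dot r-H/q=-w/q$. Differentiating $w$ and $y$ along a characteristic, we obtain
\begin{align*}
\dot w&=w\beta_v+e^\beta w\Big((1-\mu)\beta_r-\frac{\mu_r}2-\frac{(1-\mu)\lambda}{r}\Big),\\
\dot y&=y\beta_v+e^\beta y\,\frac{\mu_r}2+e^\beta w\Big(\frac\lambda r-\beta_r\Big).
\end{align*}
In the sum the centrifugal terms cancel up to a factor $\mu$:
$$\dot h=h\beta_v+e^\beta\Big((y-w)\frac{\mu_r}2+\mu w\Big(\frac\lambda r-\beta_r\Big)\Big).$$
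By \eqref{basic}, $e^\beta\beta_r\le\E/r$ and $e^\beta|\mu_r|\le(\E+e^\beta\mu)/r$. This yields \eqref{hw}.
\end{proof}

We next need a continuation criterion at the center. It follows from the small data theorem by scaling.

\begin{lemma}\label{L2}
Suppose that $\Q\cap\{v\le V\}$ contains no trapped sphere and that every ray $v<V$ is regular. Suppose also that, on $\Q\cap\{V'\le v<V\}$ for some $0<V'<V$, the function $\beta$ is bounded below and $h$ is bounded on the support of $f$. Then the ray $v=V$ is regular.
\end{lemma}

\begin{proof}
In this proof only, constants may depend on the solution. By (F1), every point $(u,V)$ with $-V\le u<V$ belongs to $\Q$. The function $f$ is bounded, so \eqref{size} and \eqref{basic} give $\mu\le Cr^2$ for $V'\le v<V$. This bound, and the bounds on $\beta$ and $h$, extend by continuity to $v=V$.

For small $\epsilon>0$, follow the curve
$$\frac{dv}{dr}=\frac{e^{-\beta}}{1-\mu}$$
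outward from the central point $v=V-\epsilon$. It is tangent to $\nabla r$ and hence spacelike, so $u$ decreases along it. It stays in $\Q$ and meets $v=V$ at a radius at most $C\epsilon$. Extended slightly past this point, it defines a smooth spacelike ball orthogonal to the Kodama field $e^{-\beta}\partial_v$. The data induced on this ball are therefore in Schwarzschild coordinates. The energy of a particle relative to its normal is $e^{-\beta}H/\sqrt{1-\mu}$, which is bounded on the support of $f$ independently of $\epsilon$.

Cut $f$ off smoothly in the part of the ball where $v>V$, and extend it by zero. This defines data on $\R^3$ in Schwarzschild coordinates. They agree with the induced data on a neighborhood of $\{v\le V\}$, and the matter lies in $\{r\le C\epsilon\}$. Dividing all lengths by $\epsilon$ leaves the momenta unchanged and multiplies $f$ by $\epsilon^2$. So for small $\epsilon$, (F3) shows that these data have a smooth, geodesically complete development.

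In that development every ingoing ray reaches the center, because $r$ is initially decreasing and is concave in the affine parameter. The domain of dependence of the neighborhood on which the data agree thus contains the rest of the ray $v=V$, including a regular central endpoint. By uniqueness and maximality, this domain belongs to $\Q$.
\end{proof}

The last two lemmas concern a step with parameters $(s',\delta,a,\Lambda,B)$. We write $C_B$ and $c_B$ for positive constants that may also depend on $B$, and $C_*$ for constants that may depend on both $\Lambda$ and $B$. These dependences are continuous, and no constant depends on $P$, $\delta$ or $a$. The function $K(\Lambda,B)$ is taken larger than a suitable multiple of the finitely many constants $C_*$ that occur. Each continuity argument is run on compact regions truncated at an increasing value of $v$. The solution is smooth on such regions, so the quantities being estimated vary continuously.

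We first follow the beam until it reaches a radius comparable to its width. The important point is that $C_0$ does not depend on $B$.

\begin{lemma}\label{L3}
There is a constant $C_0$ such that every step with $K\delta\le1$ satisfies \eqref{ceiling}. Moreover, there is an outgoing ray $\gamma\subset\Q$, defined for $s'\le v\le s'+2\delta$, on which $r\le C\delta$ and which every particle of the beam crosses inward.
\end{lemma}

\begin{proof}
Let $A\ge1$ be a large constant, fixed below. Until then, $c$ and $C$ do not depend on $A$. We take $\delta$ so small that $A\delta<\min_IR$. Let $\gamma$ be the outgoing ray from $(v,r)=(s',A\delta)$, say $u=u_1$, and let
$$D=\{s'\le v\le s'+2\delta,\ -v\le u\le u_1\}.$$
The compact set $D$ is disjoint from the center. If it were not contained in $\Q$, a minimal point of $D\setminus\Q$ would contradict (F1). Hence $D\subset\Q$. Since $r$ is nondecreasing along outgoing rays, $r\ge A\delta$ in $D$. Every characteristic in $D$ comes from the entrance of the strip.

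Assume, up to some value of $v$, that the following hold in $D$:
\begin{enumerate}
\item $\beta\ge-B-1$;
\item $h$ changes by a factor at most $2$ along the characteristics of $\psi$;
\item $w$ changes by a factor at most $2$ along those of $b$.
\end{enumerate}
Then $\E_\psi\le C_*r^2$ by \eqref{size}. On the support of $b$, \eqref{beamprop} and $\delta P\ge1$ give
\begin{equation}\label{ext}
P\le w\le10P,\qquad W\le\frac{C\delta^2P^2}{r^2},\qquad q=\frac{e^\beta W}w\le CP,\qquad h\le CP.
\end{equation}
As $b\le a\delta^{-2}P^{-4}$ and $\ell\le C\delta^2P^2$, it follows that $\E_b\le Ca\le C$. By \eqref{betav} and \eqref{hw},
$$|\beta_v|+\Big|\frac{\dot h}h\Big|+\Big|\frac{\dot w}w\Big|\le C_*+\frac C{A\delta}\qquad\text{in }D.$$
The derivative of $\beta$ along $\gamma$ is $\beta_v+\frac12e^\beta(1-\mu)\beta_r$, and it obeys the same bound by \eqref{basic}. Over a $v$-interval of length $2\delta$, these bounds integrate to at most $C_*\delta+C/A$. This is at most $1/4$ when $A$ is large and $K\delta\le1$, which improves the second and third assumptions.

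On the ray $v=s'$, \eqref{basic} and \eqref{size} give
$$0\le\beta(s',A\delta)-\beta(s',0)\le C_*A^2\delta^2\le\tfrac14.$$
Therefore
\begin{equation}\label{ongamma}
|\beta-\beta(s',0)|\le\tfrac12\qquad\text{on }\gamma.
\end{equation}
Since $\beta_r\ge0$, this improves the first assumption as well. All three consequently hold throughout $D$.

For a particle of the beam in $D$, \eqref{char} and \eqref{ext} give
$$\dot r=\frac{e^\beta(1-\mu)}2-\frac{e^{-\beta}w^2}{2W}\le C-\frac{c\,r^2}{\delta^2}\le-\frac{c\,r^2}{2\delta^2},$$
provided $A$ is large. Thus $1/r$ increases at a rate at least $c/(2\delta^2)$, while $1/r\le1/(A\delta)$ in $D$. The particle spends a $v$-interval of length at most $2\delta/(cA)$ in $D$. We now fix $A$ so that this is also less than $\delta$. The beam has entered by $v=s'+\delta$, so all of it crosses $\gamma$ before $v=s'+2\delta$. Also $r\le C\delta$ on $\gamma$, because $dr/dv\le C$ there.

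By \eqref{char}, the flux of beam particles through $\gamma$ is $\av{w/(2q)}_b\,dv$, and its integral is $N$. Each of these particles has $H\ge w/2\ge P/2$. By \eqref{massflux}, \eqref{ongamma} and \eqref{beamprop}, the mass at the future end of $\gamma$ satisfies
$$m\ge c\,e^{-\beta(s',0)}PN\ge c\,e^{-\beta(s',0)}a\delta.$$
The sphere there is not trapped, so $2m\le r\le C\delta$. This proves \eqref{ceiling}.
\end{proof}

Finally, we show that a sufficiently weak beam passes the center without causing a singularity and increases the blueshift. The admissible amplitude and the gain do not depend on $\Lambda$, which is what allows the step to be repeated.

\begin{lemma}\label{L4}
There are a constant $C_1$ and a continuous function $\kappa(B)\in(0,1]$ with the following property. In every step with $K\delta\le1$ and $a\le\kappa$, the ray $v=s'+2\delta$ is regular, $f$ has size at most $16\Lambda+C_1a\delta^{-2}$ on it, and \eqref{gain} holds.
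\end{lemma}

\begin{proof}
Let $V=\min\{V_*,s'+2\delta\}>s'$. Assume, from $v=s'$ up to some value of $v$ less than $V$, that $\beta\ge-B-1$ and that $h$ changes by a factor at most $2$ along the characteristics of $f$. Then $\E_\psi\le C_*r^2$. On the support of $b$ we have $h\le CP$, so \eqref{ranges} and \eqref{beamprop} give $q\le C_BP$ and $r\ge c_B\delta$. Hence
$$\E_b\le C_B\,a\,\mathbf 1_{\{r\ge c_B\delta\}}.$$
Integrating the bound for $m_r$ in \eqref{basic} from the center, we obtain
$$\E+e^\beta\mu\le C_*r^2+C_B\,a\,\mathbf 1_{\{r\ge c_B\delta\}}.$$
It follows from \eqref{betav} and \eqref{hw} that
\begin{equation}\label{int}
|\beta_v|+\Big|\frac{\dot h}h\Big|\le C_*+\frac{C_Ba}{\delta}.
\end{equation}
Over a $v$-interval of length $2\delta$, this integrates to at most $C_*\delta+C_Ba\le1/4$, provided $\kappa(B)$ is small and $K\delta\le1$. Since $\beta\ge\beta(v,0)$, both assumptions are improved, and so they hold for all $s'\le v<V$.

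By Lemma~\ref{L2}, the ray $V$ is regular. Thus $V<V_*$, which forces $V=s'+2\delta$. On this ray $\psi$ has size at most $16\Lambda$. The beam satisfies $b\le a\delta^{-2}P^{-4}$ and $h\le CP$, so it has size at most $C_1a\delta^{-2}$. The upper bound in \eqref{gain} follows from \eqref{int}, after decreasing $\kappa$.

For the lower bound, \eqref{bdry} and \eqref{ein} give
$$\beta(v,0)=-\log\nu(v)-Y_\psi(v)-Y_b(v),\qquad Y_\psi(v)=\int_0^{R(v)}\frac{\av q_\psi}r\,dr,$$
with $Y_b$ defined in the same way. By \eqref{char} and \eqref{basic},
$$|\dot q|\le\frac{C_B(1+\E)h}{r}\le\frac{C_*h}{r}.$$
Apply \eqref{moment} to $\psi$ and integrate over $0<r<R(v)$. Because $\E_\psi\le C_*r^2$, the boundary term at the center vanishes, and
$$|Y_\psi'(v)|\le C_*+C_*\int_0^{R(v)}\frac{\E_\psi}{r^2}\,dr\le C_*.$$
Thus $\log\nu+Y_\psi$ changes by at most $C_*\delta$ across the strip.

It remains to estimate $Y_b$, which vanishes at $v=s'$. At $v=s'+2\delta$, every particle of the beam has crossed the ray $\gamma$ of Lemma~\ref{L3}. A timelike curve cannot cross back, so the whole beam lies in $r\le C\delta$. There, by \eqref{beamprop},
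$$q=\frac{e^\beta W}{w}\ge\frac{e^\beta\ell}{r^2h}\ge c_BP.$$
Since $Y_b$ is the integral of $q/r$ against the particle measure of the beam,
$$Y_b(s'+2\delta)\ge\frac{c_BPN}{\delta}\ge c_B\,a.$$
Taking $\kappa\le c_B$ gives the lower bound in \eqref{gain}.
\end{proof}

\end{document}
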